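\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\TT}{\mathbb T^3}
\newcommand{\RR}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb E}
\newcommand{\St}{\mathbb S}
\newcommand{\Dt}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\norm}[1]{\lVert #1\rVert}
\title[Compressible Bingham and shear-thinning fluids]{Global weak solutions to the three-dimensional compressible equations of Bingham and other asymptotically Newtonian fluids}
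\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 35D30, 76N10, 76A05}
\keywords{Compressible non-Newtonian fluids, yield stress, large data, pressure decomposition, logarithmic renormalization}

\begin{document}
\begin{abstract}
We study the three-dimensional periodic equations of a barotropic
compressible fluid whose viscous stress is the sum of a Newtonian part
and the subdifferential of a convex potential of subquadratic growth.
This class contains the Bingham, Casson, Carreau, Sisko, and
Powell--Eyring fluids. For adiabatic exponents $\gamma>9$ and arbitrary
finite-energy data, vacuum included, we construct global renormalized
weak solutions that satisfy the constitutive inclusion almost everywhere.
No bound is imposed on the density or on the divergence of the velocity.
The main estimate splits the pressure into dyadic levels, each with its
own length scale. It shows that the pressure is the sum of a
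square-integrable function and a function with integrable gradient.
This decomposition permits a truncated energy argument, although the
work of the pressure is not known to be integrable. A joint logarithmic
renormalization of the density and its internal-energy defect then
yields compactness.
\end{abstract}
\maketitle

\section{Introduction and main result}

\subsection{The equations and the existence problem}
On the unit torus $\TT$ we consider the system
\begin{equation}\label{eq:system}
\begin{aligned}
 &\partial_t\rho+\Div(\rho u)=0,\\
 &\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p(\rho)
   =\mu\Delta u+(\mu+\lambda)\nabla\Div u+\Div\Sigma,\\
 &\Sigma\in\partial\Psi(Du).
\end{aligned}
\end{equation}
Here $\rho\ge0$ is the density, $u$ is the velocity, and $Du$ is the
symmetric part of $\nabla u$. The constants satisfy $\mu>0$ and
$2\mu+3\lambda\ge0$. The potential $\Psi$ is defined on symmetric
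matrices, and
\begin{equation}\label{eq:potential}
 \Psi\text{ is convex},\qquad \Psi\ge\Psi(0)=0,\qquad
 \lim_{|D|\to\infty}\frac{\Psi(D)}{|D|^2}=0.
\end{equation}
The fluid is therefore Newtonian at very large strain rates, while
its response at finite rates may be nonlinear and multivalued.
The pressure and its potential are finite sums of powers:
\begin{equation}\label{eq:pressure}
 p(\rho)=\sum_ic_i\rho^{\gamma_i},\quad
 P(\rho)=\sum_i\frac{c_i\rho^{\gamma_i}}{\gamma_i-1},\quad
 c_i>0,\quad\gamma_i>1,\quad \gamma:=\max_i\gamma_i>9.
\end{equation}

The principal examples are $\Psi(D)=\psi(|D-\frac13(\operatorname{tr}D)I|)$.
The choice $\psi'(t)=\tau_*$ is the Bingham fluid with yield stress
$\tau_*$. With $c>0$ and $0<n<1$, the choices
\[
 \psi'(t)=\tau_*+c\sqrt t,\qquad ct(1+t^2)^{(n-1)/2},\qquad ct^n,\qquad
 c\operatorname{arsinh}t
\]
give the Casson, Carreau, Sisko, and Powell--Eyring laws.

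The question is whether \eqref{eq:system} has a global weak solution
for data of arbitrary size. We answer it under
\eqref{eq:potential}--\eqref{eq:pressure}. The data are only required
to have finite energy:
\begin{equation}\label{eq:data}
 0\le\rho_0\in L^\gamma(\TT),\quad \int\rho_0>0,\quad
 m_0=0\text{ on }\{\rho_0=0\},\quad |m_0|^2/\rho_0\in L^1(\TT).
\end{equation}

\subsection{Context and the compactness mechanism}
For $\Psi=0$, global weak solutions were constructed by
Lions~\cite{Lions} and by Feireisl, Novotn\'y, and
Petzeltov\'a~\cite{FNP}. Bresch and Jabin~\cite{BJ} allowed nonmonotone
pressures and a small anisotropy. A recent preprint of Hong, Peng, and
Zhu~\cite{HPZ} reaches $\gamma>4/3$ on tori. In all these works the
stress is linear in $\nabla u$.

For incompressible fluids of constant density, nonlinear stresses are
well understood. We refer to Duvaut and Lions~\cite{DuvautLions} for
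Bingham fluids and to \cite{Wolf,DRW,BGMS} for general monotone laws.
Much less is known in the compressible case.
Basov and Shelukhin~\cite{BasovShelukhin} treated Bingham fluids in one
dimension. Mamontov~\cite{Mamontov} obtained multidimensional solutions
when the viscous stress grows faster than any power.
Feireisl, Liao, and M\'alek~\cite{FLM} considered power laws with
exponent at least $11/5$, together with a singular bulk term that keeps
$\Div u$ bounded. For general convex potentials, Abbatiello, Feireisl,
and Novotn\'y~\cite{AFN} constructed dissipative solutions, whose
momentum equation contains an unidentified Reynolds stress. The closest
result is that of Pokorn\'y and Szlenk~\cite{PS}. They treat a Newtonian
stress with a bounded nonlinear perturbation, but in the Stokes
approximation, without inertia. To our knowledge, the existence of weak
solutions to the full system \eqref{eq:system} has remained open in two
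and three dimensions, even for the Bingham law.

The difficulty is that $u$ is not an admissible test function.
In the incompressible theory one tests instead with a bounded truncation
of a velocity difference~\cite{BoccardoMurat,Wolf}. Here the pressure
obstructs this step. Its natural bound is in $L^s$ with $s<5/3$, so
$p\Div u$ need not be integrable. Moreover, after multiplication by a
cutoff in $u$, this product is no longer the rate of change of the
internal energy.

The main new step removes this obstruction. We filter the part of the
pressure of size $2^j$ at the length $2^{-7j/9}$. Below that length the
pressure is balanced by viscosity, and above it the pressure is regular.
Summation over $j$ gives
\[
 p=p^K+\Div z^K+q^K .
\]
The function $p^K$ is bounded, $z^K$ is a gradient field bounded in
$L^2H^1$, and both $\nabla q^K$ and $\rho(\partial_t+u\cdot\nabla)z^K$
are small in $L^1$. The field $u-z^K/(2\mu+\lambda)$ then solves a
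momentum equation with a bounded pressure and an integrable force, to
which truncation applies. It is a level-dependent version of the
effective velocity used for strong solutions; see, for instance,
Haspot~\cite{Haspot}.

Truncation gives a sign for the covariance of the pressure and $\Div u$.
Following Bresch and Burtea~\cite{BreschBurtea}, we use this sign in the
equation for the defect $\mathfrak D$ of the internal energy. The
remaining source is bounded by $C|\Div u|\,\mathfrak D$, so no Gronwall
argument uniform in space is available. We close the proof with the
functional
\[
                 \rho\log(1+\mathfrak D/\varepsilon),
\]
which we take from Li, Lu, and Shang~\cite{LLS}. They use it for
planar magnetohydrodynamics with density-dependent bulk viscosity, and it
requires only that the coefficient be integrable against $\rho$.
Our use of the variance of the pressure is modeled on Feireisl's
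oscillation defect measure~\cite{Feireisl}.

\subsection{Definition and statement}
We write $(v\otimes w)_{ij}=v_iw_j$ and $(\nabla u)_{ij}=\partial_ju_i$,
and take divergences by rows. Set
\[
 \St(A)=\mu A+(\mu+\lambda)(\operatorname{tr}A)I,\qquad \nu=2\mu+\lambda,
 \qquad E(t)=\int_{\TT}\Bigl(\tfrac12\rho|u|^2+P(\rho)\Bigr).
\]
Then $\St(A):A\ge\mu|A|^2$, and $\Div\St(\nabla u)$ is the linear
viscous term in \eqref{eq:system}. The initial energy is
$E(0)=\int(|m_0|^2/2\rho_0+P(\rho_0))$.

\begin{definition}\label{def:weak}
A finite-energy renormalized weak solution is a triple $(\rho,u,\Sigma)$
such that, for every $T<\infty$,
\[
 0\le\rho\in C_{\rm weak}([0,T];L^\gamma),\qquad u\in L^2(0,T;H^1),\qquad
 \Sigma\in L^2((0,T)\times\TT),
\]
and the following conditions hold.
\begin{enumerate}
\item The continuity equation holds in distributions with
$\rho(0)=\rho_0$. For every $b\in C^1([0,\infty))$ with bounded derivative,
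\[
 \partial_tb(\rho)+\Div(b(\rho)u)=(b(\rho)-\rho b'(\rho))\Div u .
\]
\item For every $\varphi\in C_c^\infty([0,\infty)\times\TT;\RR^3)$,
\[
 \iint\bigl[\rho u\cdot\varphi_t+\rho u\otimes u:\nabla\varphi
 +p(\rho)\Div\varphi-(\St(\nabla u)+\Sigma):\nabla\varphi\bigr]
 +\int m_0\cdot\varphi(0)=0 .
\]
\item $\Sigma\in\partial\Psi(Du)$ almost everywhere in $(0,\infty)\times\TT$.
\item For almost every $t>0$,
\begin{equation}\label{eq:energy}
 E(t)+\int_0^t\!\!\int_{\TT}\bigl(\St(\nabla u):\nabla u+\Sigma:Du\bigr)\le E(0).
\end{equation}
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $\mu>0$ and $2\mu+3\lambda\ge0$, and assume \eqref{eq:potential},
\eqref{eq:pressure}, and \eqref{eq:data}. Then \eqref{eq:system} has a
global finite-energy renormalized weak solution. Its pressure belongs to
$L^{5/3-1/\gamma}((0,T)\times\TT)$ for every $T<\infty$.
\end{theorem}

\begin{remark}
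There is no smallness condition on the data or on $\Psi$. In particular,
the yield stress may be arbitrarily large. The inclusion (3) also holds
in rigid zones and on the vacuum set. Only the largest exponent in
\eqref{eq:pressure} is required to exceed $9$, and its coefficient may
be arbitrarily small.
\end{remark}

\subsection{Organization}
Section~\ref{sec:prelim} collects the tools.
Section~\ref{sec:uniform} introduces the regularized problem and proves
the pressure decomposition. Section~\ref{sec:fixed} solves that problem
at a fixed parameter. Section~\ref{sec:compact} proves compactness of
the density and then of the velocity gradient.
Section~\ref{sec:limit} completes the proof of Theorem~\ref{thm:main},
and Section~\ref{sec:scope} lists what is not covered.

\section{Preliminaries}\label{sec:prelim}

Fix $T<\infty$ and put $Q=(0,T)\times\TT$. The symbol $\norm\cdot_q$
denotes the norm of $L^q(Q)$, and $L^aL^b=L^a(0,T;L^b(\TT))$.
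We write $\Dt=\partial_t+u\cdot\nabla$. The operator $\Delta^{-1}$
annihilates constants. We fix a mollifier $\eta$ on $\RR^3$ of unit mass
that is the square of a smooth radial function supported in the unit
ball. Thus $\int|\nabla\eta|^2/\eta<\infty$. As usual,
$\eta_\ell=\ell^{-3}\eta(\cdot/\ell)$.

The first lemma is the chain rule of DiPerna and Lions~\cite{DL};
see also \cite[Chapter~6]{NS}.

\begin{lemma}[Renormalization]\label{lem:renorm}
Let $u\in L^2H^1$, and let $r=(r_1,\dots,r_k)\in L^\infty L^\gamma$,
$\gamma>4$, solve $\partial_tr_i+\Div(r_iu)=h_i\in L^2(Q)$.
Then $r\in C([0,T];L^q)$ for $q<\gamma$. If $\Phi\in C^1$ and
$\nabla\Phi$ grows at most linearly, then
\[
 \partial_t\Phi(r)+\Div(\Phi(r)u)
 =\nabla\Phi(r)\cdot h+(\Phi(r)-r\cdot\nabla\Phi(r))\Div u .
\]
\end{lemma}

We use the fundamental theorem on Young measures~\cite{Ball}.
A sequence $X_n$ bounded in $L^1(Q;\RR^k)$ has a subsequence that
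generates probability measures indexed by $(t,x)$. We denote their
variable by $X_\bullet$, and their mean, variance, and covariance by
$\E$, $\Var$, and $\Cov$. Let $F$ be a Carath\'eodory function. If
$F(\cdot,X_n)$ is equi-integrable, it converges weakly in $L^1$ to
$\E F(\cdot,X_\bullet)$. If $F\ge0$, then
$\liminf\int F(\cdot,X_n)\ge\int\E F(\cdot,X_\bullet)$.
The measures are Dirac masses exactly where $X_n$ converges in measure.

Let $\Pi_a$ be the projection of $\RR^3$ onto the closed ball of radius
$a$. For $R,N>0$, define $\Theta=\Theta_{R,N}$ by $\Theta(0)=0$ and
\[
 \Theta'(v)=\frac1N\int_{Re^{-N}}^R\Pi_a(v)\frac{\dd a}a .
\]

\begin{lemma}[Averaged truncations]\label{lem:theta}
The function $\Theta$ is convex and of class $C^2$, with
$|\Theta'|\le R$ and $0\le\Theta''\le I$. The function
$\Theta^*=v\cdot\Theta'-\Theta$ is bounded and Lipschitz.
There is a continuous $\alpha:\RR^3\to[0,1]$ such that
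\begin{equation}\label{eq:hessian}
 0\le\Theta''(v)-\alpha(v)I\le N^{-1}I .
\end{equation}
If $|v|\le Re^{-N}$, then $\alpha(v)=1$ and $\Theta''(v)=I$.
\end{lemma}
\begin{proof}
The derivative of $\Pi_a$ is $I$ for $|v|<a$. For $|v|>a$ it is
$a/|v|$ times an orthogonal projection. Take
$\alpha(v)=N^{-1}\int_{Re^{-N}}^R\mathbf 1_{|v|<a}\dd a/a$.
The remainder is at most $N^{-1}\int_0^{|v|}\dd a/|v|=N^{-1}$.
Finally, $\Theta^*$ is the corresponding average of $\frac12|\Pi_av|^2$.
\end{proof}

\begin{lemma}[Chain inequality]\label{lem:chain}
Let $\rho\ge0$ solve $\partial_t\rho+\Div(\rho u)=0$, with
$\rho,\rho u\in L^2(Q)$. Suppose that $v\in L^2H^1$,
$\rho v\otimes u\in L^2(Q)$, and
\[
 \partial_t(\rho v)+\Div(\rho v\otimes u)=\Div A+F,\qquad
 A\in L^2(Q),\quad F\in L^1(Q).
\]
Then, for $0\le\varphi\in C_c^\infty(Q)$,
\[
 \int_QA:\nabla(\varphi\Theta'(v))
 \le\int_Q\rho\Theta(v)\Dt\varphi+\int_Q\varphi F\cdot\Theta'(v).
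\]
\end{lemma}
\begin{proof}
A subscript $-$ denotes evaluation at time $t-h$, and a subscript $h$
denotes the average over $(t-h,t)$. For almost every $t$,
\[
 h^{-1}(\rho v-\rho_-v_-)=\Div(A-\rho v\otimes u)_h+F_h,\qquad
 h^{-1}(\rho-\rho_-)=-\Div(\rho u)_h .
\]
Both identities can be tested with bounded $H^1$ functions. By convexity,
\[
 (\rho v-\rho_-v_-)\cdot\Theta'(v)
 \ge\rho\Theta(v)-\rho_-\Theta(v_-)+(\rho-\rho_-)\Theta^*(v).
\]
Test the first identity with $\varphi\Theta'(v)$ and the second with
$\varphi\Theta^*(v)$. Integrating in time and letting $h\downarrow0$ gives
\[
 \int_Q\bigl[-\rho\Theta(v)\varphi_t+\rho u\cdot\nabla(\varphi\Theta^*(v))\bigr]
 \le\int_Q\bigl[(\rho v\otimes u-A):\nabla(\varphi\Theta'(v))
       +\varphi F\cdot\Theta'(v)\bigr].
\]
Since $\nabla_v\Theta^*=\Theta''v$, the two convective terms differ by
$\rho\Theta(v)u\cdot\nabla\varphi$.
\end{proof}

The next regularization is due to Landes~\cite{Landes}.

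\begin{lemma}[Time regularization]\label{lem:landes}
Let $y\in L^2H^1$, $0\le\rho\in L^2(Q)$, and $0\le\varphi\in L^\infty(Q)$.
There are $w^i\in H^1(0,T;C^1(\TT))$ with $w^i\to y$ in $L^2H^1$ and
\[
 \liminf_{i\to\infty}\int_Q\varphi\rho\,\partial_tw^i\cdot\Theta'(y-w^i)\ge0 .
\]
\end{lemma}
\begin{proof}
Solve $\partial_tw=k(\eta_\ell*y-w)$ with $w(0)=0$. As $\ell\downarrow0$,
we have $w\to w_k$ in $L^2H^1$ and $\partial_tw\to k(y-w_k)$ in $L^2(Q)$.
The integral therefore tends to
$k\int\varphi\rho(y-w_k)\cdot\Theta'(y-w_k)\ge0$.
Since $w_k\to y$ in $L^2H^1$ as $k\to\infty$, a diagonal sequence has
the required properties.
\end{proof}

\section{Uniform estimates for the regularized problem}\label{sec:uniform}

\subsection{The approximation}
For $0<\delta<1$, let $\Psi_\delta$ be the Moreau--Yosida regularization
of $\Psi$. It is convex, its gradient is Lipschitz, and
$0\le\Psi_\delta\le\Psi$. Moreover~\cite{Brezis},
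\begin{equation}\label{eq:yosida}
 \nabla\Psi_\delta(D)\in\partial\Psi\bigl(D-\delta\nabla\Psi_\delta(D)\bigr),
 \qquad |\nabla\Psi_\delta(D)|\le\epsilon|D|+C_\epsilon
\end{equation}
for every $\epsilon>0$. The constant $C_\epsilon$ is independent of
$\delta$, because $|\nabla\Psi_\delta(D)|\le\min|\partial\Psi(D)|$ and
\eqref{eq:potential} holds. Given $u$, define $\zeta$, $\tau$, and
$\Sigma$ by
\begin{equation}\label{eq:zeta}
 \delta\zeta_t+\zeta=\eta_\delta*Du,\quad\zeta(0)=0,\qquad
 \tau=\nabla\Psi_\delta(\zeta),\qquad\Sigma=\eta_\delta*\tau .
\end{equation}
Thus $\zeta$ is a space-time mollification of $Du$, and
$\norm\zeta_2\le\norm{Du}_2$. We also have
\begin{equation}\label{eq:work}
 \tau:\eta_\delta*Du=\tau:\zeta+\delta\,\partial_t\Psi_\delta(\zeta),
 \qquad\tau:\zeta\ge0 .
\end{equation}

\begin{definition}\label{def:delta}
A $\delta$-solution on $[0,T]$ consists of
$0\le\rho\in L^\infty L^\gamma$, $u\in L^2H^1\cap L^5(Q)$, and a force
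$g$ with $\norm g_{5/4}\le\delta^{1/5}E(0)^{4/5}$. They satisfy the
continuity equation and
\begin{equation}\label{eq:delta-momentum}
 \partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p(\rho)
 =\Div(\St(\nabla u)+\Sigma)+g
\end{equation}
weakly, with their initial data and with $\Sigma$ given by
\eqref{eq:zeta}. In addition, for almost every $t$,
\begin{equation}\label{eq:delta-energy}
 E(t)+\int_0^t\!\!\int_{\TT}\bigl(\St(\nabla u):\nabla u+\tau:\zeta\bigr)\le E(0).
\end{equation}
\end{definition}

The norm of $u$ in $L^5(Q)$ may depend on $\delta$. It serves only to
justify Lemma~\ref{lem:chain}. In the rest of this section we consider a
$\delta$-solution. Constants depend on $T$, on the constitutive laws,
on an upper bound for $E(0)$, and on a lower bound for the mass. They do
not depend on $\delta$.

\subsection{Integrability of the pressure}
By \eqref{eq:delta-energy} and the mass-weighted Poincar\'e inequality,
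\begin{equation}\label{eq:basic}
 \norm p_{L^\infty L^1}+\norm{\rho|u|^2}_{L^\infty L^1}
 +\norm u_{L^2H^1}+\norm\Sigma_2\le C .
\end{equation}
Here $p=p(\rho)$. Put
\[
 s=\frac53-\frac1\gamma\in\Bigl(\frac{14}9,\frac53\Bigr),\qquad
 \frac1{r_1}=\frac1s-\frac12,\qquad\frac1{r_2}=\frac1s-\frac16 .
\]
The function $\rho|u|^2$ is bounded in
$L^\infty L^1\cap L^1L^{3\gamma/(\gamma+3)}$. The momentum is bounded in
$L^\infty L^{2\gamma/(\gamma+1)}\cap L^2L^{6\gamma/(\gamma+6)}$.
Interpolation gives
\begin{equation}\label{eq:interp}
 \norm{\rho|u|^2}_s+\norm{\rho u}_{L^{r_1}L^{r_2}}
 +\norm{\rho u}_{L^\infty L^{3/2}}\le C .
\end{equation}
In particular, $\rho u$ is bounded in $L^2(Q)$.

Call a vector field $\psi$ admissible if $\psi\in L^\infty W^{1,q}$ for
all finite $q$, $\Div\psi$ is bounded, and $\psi_t\in L^2(Q)$.
By mollification, \eqref{eq:delta-momentum} can be tested with
$\vartheta(t)\psi$, where $\vartheta\in C_c^\infty(0,T)$.
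Letting $\vartheta\uparrow1$ with $\int|\vartheta'|\le2$, we obtain
\begin{equation}\label{eq:test}
 \int_Qp\Div\psi\le
 C\bigl(\norm{\nabla\psi}_2+\norm\psi_5+\norm\psi_{L^\infty L^3}\bigr)
 +\Bigl|\int_Q\rho u\cdot\Dt\psi\Bigr| .
\end{equation}

The following estimate is Lions' pressure estimate~\cite{Lions}.
We prove it because of the additional forces.

\begin{proposition}\label{prop:pressure}
We have $\norm p_s\le C$.
\end{proposition}
\begin{proof}
For $k\ge1$, let $b=((1+p)^{-1}+k^{-1})^{1-s}$, regarded as a function
of $\rho$. It is bounded, $|\rho b'|\le Cb$, and $b^{s'}\le(1+p)b$.
Since $s-1<2/3$, it is bounded in $L^\infty L^{3/2}$ uniformly in $k$.
The field $\psi=\nabla\Delta^{-1}b$ is admissible, and
Lemma~\ref{lem:renorm} gives
\[
 \Dt\psi=(u\cdot\nabla)\psi-\nabla\Delta^{-1}\Div(bu)
 +\nabla\Delta^{-1}\bigl((b-\rho b')\Div u\bigr).
\]
Set $X=\norm b_{s'}$. By Sobolev embedding, $\Delta^{-1}\Div(\rho u)$ is
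bounded in $L^{r_1}(Q)$. The three terms of $\int\rho u\cdot\Dt\psi$ are
therefore bounded by constant multiples of
\[
 \norm{\rho|u|^2}_sX,\qquad
 \norm{\rho u}_{L^{r_1}L^{r_2}}\norm u_{L^2L^6}X,\qquad
 \norm{\Delta^{-1}\Div(\rho u)}_{r_1}\norm{\nabla u}_2X .
\]
Furthermore, $s'>5/2$, $\norm\psi_{L^\infty L^3}\le C$, and
$\norm\psi_5^2\le C\norm\psi_{L^\infty L^3}\norm{\nabla\psi}_{5/2}$.
The spatial mean of $b$ is bounded. Thus \eqref{eq:test} yields
\[
 X^{s'}\le\int_Q(1+p)b\le C(1+X).
\]
Let $k\to\infty$.
\end{proof}

Writing $\rho|u|=\rho^{1/2}(\rho|u|^2)^{1/2}$, we deduce
\begin{equation}\label{eq:kappa}
 \norm\rho_{\gamma s}+\norm{\rho(1+|u|)}_\kappa\le C,\qquad
 \frac1\kappa=\frac{1+1/\gamma}{2s}<\frac12 .
\end{equation}

\subsection{Decomposition of the pressure by levels}
Choose a smooth partition of unity $(\chi_j)_{j\ge0}$ on $[0,\infty)$,
with $\chi_0$ supported in $[0,2]$ and $\chi_j$ supported in
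$[2^{j-1},2^{j+1}]$ for $j\ge1$. Define
\[
 p_j=\int_0^{p}\chi_j(t)\dd t,\qquad p^K=\sum_{j<K}p_j,\qquad
 \ell_j=2^{-7j/9}.
\]
Each of $p_j$, $p^K$, and $p-p^K$ is a nondecreasing $1$-Lipschitz
function of $p$. The kernel
\[
 \Gamma_j(x)=\frac x{4\pi|x|^3}\Bigl(1-\int_{|h|<|x|}\eta_{\ell_j}(h)\dd h\Bigr)
\]
is a gradient, vanishes for $|x|\ge\ell_j$, and satisfies
$\Div\Gamma_j=\delta_0-\eta_{\ell_j}$. Away from the origin,
$|\Gamma_j|\le C|x|^{-2}$ and $|\nabla\Gamma_j|\le C|x|^{-3}$.
For $K\ge1$, set
\[
 z_j=\Gamma_j*p_j,\qquad z^K=\sum_{j\ge K}z_j,\qquad
 q^K=\sum_{j\ge K}\eta_{\ell_j}*p_j .
\]

\begin{proposition}[Pressure decomposition]\label{prop:decomp}
The field $z^K$ is curl-free, and
\begin{equation}\label{eq:decomp}
 p=p^K+\Div z^K+q^K .
\end{equation}
There are $C,\theta>0$, independent of $K$ and $\delta$, such that
\begin{gather}
 \norm{\nabla z^K}_2\le C,\label{eq:z-L2}\\
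 \norm{z^K}_5+\norm{\nabla z^K}_{3/2}+\norm{q^K}_1+\norm{\nabla q^K}_1
 \le C2^{-\theta K},\label{eq:small}\\
 \norm{\partial_t(\rho z^K)+\Div(\rho z^K\otimes u)}_1\le C2^{-\theta K}.
 \label{eq:inertia}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Estimates at one level.}
For $j\ge1$, let $A_j=\{p\ge2^{j-1}\}$. Then
$0\le p_j\le2^{j+1}\mathbf 1_{A_j}$ and $|A_j|\le C2^{-js}$.
Each time section of $A_j$ has measure at most $C2^{-j}$.
Since $\norm{\Gamma_j}_{L^1}\le C\ell_j$ and
$\Div z_j=p_j-\eta_{\ell_j}*p_j$, we have
\begin{equation}\label{eq:one-level}
\begin{gathered}
 \norm{z_j}_5\le C\ell_j2^{j(1-s/5)},\qquad
 \norm{z_j}_{L^\infty L^3}\le C\ell_j2^{2j/3},\\
 \norm{\nabla z_j}_{3/2}+\norm{p_j}_1\le C2^{j(1-2s/3)} .
\end{gathered}
\end{equation}
The last bound uses the Calder\'on--Zygmund inequality. All three bounds
decay geometrically, because $s>14/9$.

By Lemma~\ref{lem:renorm} and the inequality $\rho p'\le\gamma p$,
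\[
 \partial_tp_j+\Div(p_ju)=h_j,\qquad
 |h_j|\le C2^j\mathbf 1_{A_j}|\Div u| .
\]
Consequently,
\[
 \Dt z_j(x)=\Gamma_j*h_j(x)
 +\sum_k\int\partial_k\Gamma_j(h)\bigl(u_k(x)-u_k(x-h)\bigr)p_j(x-h)\dd h .
\]
The local part of the distribution $\partial_k\Gamma_j$ cancels in this
commutator. The remaining integral converges absolutely, since
$\norm{u-u(\cdot-h)}_2\le|h|\norm{\nabla u}_2$.
For $2\le b\le\infty$ and $1/a=1/2+1/b$, Minkowski's and H\"older's
inequalities give
\[
 \norm{\Dt z_j}_a\le C\ell_j2^j|A_j|^{1/b}\le C\ell_j2^{j(1-s/b)} .
\]
The choice $b=\infty$ shows that $z_j$ is admissible. Now take
$1/b=1/2-1/\kappa$. Then $1-s/b=2/3+1/\gamma$, and \eqref{eq:kappa} gives
\begin{equation}\label{eq:level-inertia}
 \norm{\rho(1+|u|)\Dt z_j}_1\le C2^{j(2/3+1/\gamma-7/9)} .
\end{equation}
The exponent is negative because $\gamma>9$. Since
$\partial_t(\rho z_j)+\Div(\rho z_j\otimes u)=\rho\Dt z_j$,
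summation proves \eqref{eq:inertia}. It also proves \eqref{eq:decomp}
and all of \eqref{eq:small} except the bound on $\nabla q^K$.

\medskip\noindent\emph{The quadratic estimate.}
Let $J\subset\{1,2,\dots\}$ be finite, and put $Z=\sum_{j\in J}z_j$.
For $(t,x)\in Q$ and $h\in\RR^3$, define
\[
 a_j=p_j(t,x)-p_j(t,x-\ell_jh),\qquad d_j=p(t,x)-p(t,x-\ell_jh).
\]
These numbers have the same sign, and $|a_j|\le\min\{|d_j|,2^{j+1}\}$.
We have $\Div Z=\int\eta(h)\sum_Ja_j\dd h$. Since $\eta$ is even,
\[
 \mathcal V:=\int_Qp\Div Z=\frac12\int_Q\int\eta(h)\sum_{j\in J}a_jd_j\dd h .
\]
We claim that
\begin{equation}\label{eq:pointwise}
 \Bigl(\sum_{j\in J}|a_j|\Bigr)^2\le C\sum_{j\in J}a_jd_j .
\end{equation}
At most five indices satisfy $2^{j-2}\le p(t,x)\le2^{j+2}$, and for
these we use $a_j^2\le a_jd_j$. For any other index, $a_j\ne0$ forces
$|d_j|\ge2^{j-2}$, because $\chi_j$ is supported in $[2^{j-1},2^{j+1}]$.
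Summing over these other indices only, we find
\[
 \Bigl(\sum_j|a_j|\Bigr)^2\le2\sum_j|a_j|\sum_{i\le j}2^{i+1}
 \le8\sum_j2^j|a_j|\le32\sum_ja_jd_j .
\]
This proves \eqref{eq:pointwise}. As $Z$ is curl-free, Jensen's
inequality gives
$\norm{\nabla Z}_2^2=\norm{\Div Z}_2^2\le C\mathcal V$.
On the other hand, \eqref{eq:test}, \eqref{eq:one-level}, and
\eqref{eq:level-inertia} give $\mathcal V\le C(1+\norm{\nabla Z}_2)$.
Hence $\mathcal V\le C$ uniformly in $J$, and \eqref{eq:z-L2} follows.

\medskip\noindent\emph{The filtered part.}
Since $\nabla\eta$ has mean zero,
\[
 |\nabla(\eta_{\ell_j}*p_j)|\le\ell_j^{-1}\int|\nabla\eta(h)||a_j|\dd h .
\]
For each $h$, the set where $a_j\ne0$ has measure at most $2|A_j|$.
The Cauchy--Schwarz inequality and the bound $a_j^2\le a_jd_j$ yield
\begin{equation}\label{eq:level-gradient}
 \norm{\nabla(\eta_{\ell_j}*p_j)}_1
 \le\ell_j^{-1}\Bigl(2|A_j|\int\frac{|\nabla\eta|^2}\eta\Bigr)^{1/2}
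 \Bigl(\int_Q\int\eta\,a_j^2\dd h\Bigr)^{1/2}
 \le C2^{j(7/9-s/2)} .
\end{equation}
This exponent is also negative because $\gamma>9$.
Summation completes the proof of \eqref{eq:small}.
\end{proof}

\section{Solvability at a fixed parameter}\label{sec:fixed}

For fixed $\delta$, the stress $\Sigma$ is a smoothing function of $u$.
The regularized problem is therefore the Newtonian system with a force
of lower order.

\begin{proposition}\label{prop:fixed}
For all $\delta\in(0,1)$ and $T<\infty$, and for all smooth data with
positive density, there is a $\delta$-solution on $[0,T]$.
\end{proposition}

\begin{proof}
We use the classical scheme
\begin{equation}\label{eq:scheme}
\begin{aligned}
 &\rho_t+\Div(\rho u)=\epsilon\Delta\rho,\\
 &(\rho u)_t+\Div(\rho u\otimes u)+\nabla p(\rho)
 +\epsilon(\nabla\rho\cdot\nabla)u=\Div\St(\nabla u)+\mathbf f .
\end{aligned}
\end{equation}
For $\mathbf f=0$ and an increasing pressure with growth exponent larger
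than $4$, the following is proved in \cite[Sections~2--3]{FNP}; see also
\cite[Chapter~7]{NS}. The Galerkin approximations of \eqref{eq:scheme}
exist globally and converge to a weak solution. As $\epsilon\downarrow0$,
the densities are bounded in $L^{\gamma+1}(Q)$ and converge strongly.
The limit is a finite-energy weak solution of the system with
$\epsilon=0$. On the torus, $\nabla\Delta^{-1}$ replaces the Bogovskii
operator used there. Since $\gamma>4$, no artificial pressure is needed.

We take $\mathbf f=\Div\Sigma-\delta|u|^3u$, with $\Sigma$ defined by
\eqref{eq:zeta}, and check each place where this term enters.

On a Galerkin space, $u\mapsto\mathbf f$ is causal and locally Lipschitz.
The local fixed-point argument is therefore unchanged.
By \eqref{eq:work},
\[
 -\int_0^t\!\!\int_{\TT}\mathbf f\cdot u
 =\delta\int_{\TT}\Psi_\delta(\zeta(t))
 +\int_0^t\!\!\int_{\TT}\bigl(\tau:\zeta+\delta|u|^5\bigr)\ge0 .
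\]
Thus the usual energy bounds persist, and $\delta\norm u_5^5\le E(0)$
up to an error that vanishes with the Galerkin approximation of the data.
In particular, $\mathbf f$ is bounded in $L^{5/4}(Q)$, uniformly in the
Galerkin dimension and in $\epsilon$. This suffices for the time
compactness of the momentum.

In the $L^{\gamma+1}$ estimate and in the effective-flux identity,
$\mathbf f$ is paired with a smooth cutoff times $\nabla\Delta^{-1}\rho$.
The density is bounded in $L^\infty L^\gamma$ with $\gamma>3$, and
$\rho_t$ is bounded in $L^2H^{-1}$. Hence $\nabla\Delta^{-1}\rho$
converges uniformly on $Q$ along a subsequence. The pairing is bounded
and converges to the pairing of the limits. It therefore cancels from
the effective-flux identity, and strong convergence of the density
follows as in the cited proofs.

In both limit passages, weak convergence of $u$ in $L^2H^1$ implies
uniform convergence of $\zeta$. Thus \eqref{eq:zeta} is preserved.
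The damping term converges weakly to a force $g$, which we do not need
to identify, and $\norm g_{5/4}\le\delta^{1/5}E(0)^{4/5}$.
Lower semicontinuity gives $u\in L^5(Q)$ and \eqref{eq:delta-energy}.
\end{proof}

\section{Truncated energy inequality and compactness}\label{sec:compact}

Let $\delta_n\downarrow0$, and let $(\rho_n,u_n,g_n)$ be
$\delta_n$-solutions on $[0,T]$ with bounded initial energies.
Assume that $\rho_n(0)\to\rho_0$ in $L^\gamma$ and $\int\rho_0>0$.

\begin{proposition}[Compactness]\label{prop:compact}
Along a subsequence, $\rho_n\to\rho$ and $\nabla u_n\to\nabla u$ in
measure on $Q$. Moreover, $\Sigma_n\weakto\Sigma$ in $L^2(Q)$, and
$\Sigma\in\partial\Psi(Du)$ almost everywhere.
\end{proposition}

The proof occupies the rest of this section. Subsequences are not relabeled.

\subsection{Convergences that follow from the bounds}
We may assume that $u_n\weakto u$ in $L^2H^1$, $\Sigma_n\weakto\Sigma$ in
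$L^2(Q)$, and $\rho_n\to\rho$ in $C_{\rm weak}([0,T];L^\gamma)$.
In particular, $\rho_n\to\rho$ in $C([0,T];W^{-1,3})$, and
$\rho_nu\to\rho u$ in $L^2H^{-1}$. The momenta are bounded in
$L^\infty L^{3/2}$, and their time derivatives are bounded in
$L^1H^{-3}$. By \cite{Simon}, they converge in $L^2H^{-1}$, necessarily
to $\rho u$. Pairing $\rho_nu_n-\rho_nu$ with $u_n-u$ gives the first of
the limits
\begin{equation}\label{eq:kinetic}
 \int_Q\rho_n|u_n-u|^2\to0,\qquad\int_Q\rho\,|u_n-u|^2\to0 .
\end{equation}
The second follows because $|u_n-u|^2$ is bounded in $L^1W^{1,3/2}$.

For fixed $j$, the functions $p_{j,n}$ are bounded, and their time
derivatives are bounded in $L^2H^{-1}$. Their convolutions with the fixed
kernels $\Gamma_j$ and $\eta_{\ell_j}$ are therefore compact in every
$L^q(Q)$, $q<\infty$. By \eqref{eq:small}, for each $K$,
\begin{equation}\label{eq:z-conv}
 z_n^K\to z^K\text{ in }L^5(Q),\qquad q_n^K\to q^K\text{ in }L^1(Q).
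\end{equation}
From now on, $z^K$ and $q^K$ denote these limits. The bounds
\eqref{eq:z-L2} and \eqref{eq:small} for $z^K$ are inherited from $z_n^K$.

We also assume that
$(\rho_n,u_n,\nabla u_n,\Sigma_n,\zeta_n,\tau_n,\nabla z_n^K)$ generates
a Young measure for every $K$. Write $p_\bullet=p(\rho_\bullet)$ and
$p^K_\bullet=p^K(\rho_\bullet)$. Nonnegativity of the density and
\eqref{eq:kinetic} give
\begin{equation}\label{eq:dichotomy}
 \rho_\bullet=0\ \text{ on }\{\rho=0\},\qquad
 u_\bullet=u\ \text{ on }\{\rho>0\}.
\end{equation}
By \eqref{eq:decomp} and \eqref{eq:z-conv},
\begin{equation}\label{eq:young-decomp}
 p_\bullet=p^K_\bullet+\Div z^K_\bullet+q^K .
\end{equation}
Taking $K=1$ and using \eqref{eq:z-L2}, we conclude that
\begin{equation}\label{eq:variance}
 \Var(p_\bullet)\in L^1(Q).
\end{equation}

\begin{lemma}\label{lem:monotone}
Almost everywhere, $\tau_\bullet\in\partial\Psi(\zeta_\bullet)$,
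$\E\tau_\bullet=\Sigma$, and $\Cov(\Sigma_\bullet,\nabla u_\bullet)\ge0$.
\end{lemma}
\begin{proof}
The first statement follows from \eqref{eq:yosida}, since the graph of
$\partial\Psi$ is closed and $\delta_n\tau_n\to0$. By \eqref{eq:zeta},
$\E\tau_\bullet=\Sigma$ and $\E\zeta_\bullet=Du$.
The growth bound in \eqref{eq:yosida} makes $|\tau_n|^2$ and
$|\Sigma_n|^2$ equi-integrable. For $\varphi\in C_c^\infty(Q)$,
\eqref{eq:work} gives
\[
 \int_Q\varphi\,\Sigma_n:\nabla u_n
 =\int_Q\varphi\,\tau_n:\eta_{\delta_n}*Du_n+O(\delta_n)
 =\int_Q\varphi\,\tau_n:\zeta_n+O(\delta_n).
\]
Thus $\Cov(\Sigma_\bullet,\nabla u_\bullet)=\Cov(\tau_\bullet,\zeta_\bullet)$.
The last covariance is half the mean of $(\tau-\tau'):(\zeta-\zeta')$
over two independent samples. It is nonnegative by monotonicity.
\end{proof}

\subsection{The truncated energy inequality}
Fix $K$ and set
\[
 y_n=u_n-z_n^K/\nu,\qquad y=u-z^K/\nu,\qquad H_n=\Sigma_n-p_n^KI .
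\]
Since $z_n^K$ is curl-free, $\Div\St(\nabla z_n^K)=\nu\nabla\Div z_n^K$.
Proposition~\ref{prop:decomp} therefore turns \eqref{eq:delta-momentum} into
\begin{equation}\label{eq:y}
 \partial_t(\rho_ny_n)+\Div(\rho_ny_n\otimes u_n)
 =\Div(\St(\nabla y_n)+H_n)+f_n,
\end{equation}
where
\[
 f_n=g_n-\nabla q_n^K
 -\nu^{-1}\bigl[\partial_t(\rho_nz_n^K)+\Div(\rho_nz_n^K\otimes u_n)\bigr],
 \qquad\limsup_n\norm{f_n}_1\le C2^{-\theta K}.
\]
The norms $\norm{\nabla y_n}_2$ and $\norm{H_n}_1$ are bounded uniformly
in $n$ and $K$. For fixed $K$, the sequence $|H_n|^2$ is equi-integrable.
Introduce the fluctuations
\[
 V=u_\bullet-u=y_\bullet-y,\qquad G=\nabla y_\bullet-\nabla y .
\]

\begin{lemma}\label{lem:master}
For all $R,N>0$ and $0\le\varphi\in C_c^\infty(Q)$,
\begin{equation}\label{eq:master}
\begin{aligned}
 &\int_Q\varphi\,\E\bigl[\mu\alpha(V)|G|^2
   +(\St(\nabla y)+H_\bullet):\Theta''(V)G\bigr]\\
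 &\qquad\le\frac CN\norm\varphi_\infty
   +CR\bigl(\norm{\nabla\varphi}_\infty+2^{-\theta K}\norm\varphi_\infty\bigr).
\end{aligned}
\end{equation}
The constant $C$ is independent of $K$, $R$, $N$, and $\varphi$.
\end{lemma}
\begin{proof}
Let $w=w^i$ be given by Lemma~\ref{lem:landes}, and put $v_n=y_n-w$.
For each $n$, the fields $u_n$ and $v_n$ lie in $L^5(Q)$.
Also $\rho_n\in L^{10}(Q)$, by \eqref{eq:kappa}. Hence
$\rho_nv_n\otimes u_n\in L^2(Q)$, and Lemma~\ref{lem:chain} applies.
With \eqref{eq:y}, it gives
\begin{equation}\label{eq:pre-master}
\begin{aligned}
 &\int_Q\varphi(\St(\nabla y_n)+H_n):\Theta''(v_n)\nabla v_n
 \le R\bigl(C\norm{\nabla\varphi}_\infty+\norm\varphi_\infty\norm{f_n}_1\bigr)\\
 &\qquad+\int_Q\rho_n\Theta(v_n)(\varphi_t+u_n\cdot\nabla\varphi)
 -\int_Q\varphi\rho_n(w_t+u_n\cdot\nabla w)\cdot\Theta'(v_n).
\end{aligned}
\end{equation}

By \eqref{eq:kinetic} and \eqref{eq:z-conv},
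$\sqrt{\rho_n}\,(y_n-y)\to0$ in $L^2(Q)$. Both $\Theta$ and $\Theta'$ are
Lipschitz. As $n\to\infty$, the second line of \eqref{eq:pre-master}
therefore tends to
\[
 \int_Q\rho\Theta(y-w)\Dt\varphi
 -\int_Q\varphi\rho(w_t+u\cdot\nabla w)\cdot\Theta'(y-w).
\]
Now let $i\to\infty$. The first integral tends to zero. So does the term
containing $u\cdot\nabla w$, because $\rho u\in L^2(Q)$ and
$\Theta'(y-w)\to0$ boundedly in measure. The term containing $w_t$ has a
nonpositive upper limit by Lemma~\ref{lem:landes}.

On the left of \eqref{eq:pre-master}, write
$\St(\nabla y_n)=\St(\nabla v_n)+\St(\nabla w)$. By \eqref{eq:hessian},
\[
 \St(\nabla v_n):\Theta''(v_n)\nabla v_n
 \ge\mu\alpha(v_n)|\nabla v_n|^2-CN^{-1}|\nabla v_n|^2 .
\]
The first term on the right is nonnegative, and the integral of the
second is $O(N^{-1})$ uniformly in $K$. The remaining product
$(\St(\nabla w)+H_n):\Theta''(v_n)\nabla v_n$ is equi-integrable.
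Up to an error $CN^{-1}\norm\varphi_\infty$, the lower limit of the
left side is thus at least
\[
 \int_Q\varphi\,\E\bigl[\mu\alpha(y_\bullet-w)|\nabla y_\bullet-\nabla w|^2
 +(\St(\nabla w)+H_\bullet):\Theta''(y_\bullet-w)(\nabla y_\bullet-\nabla w)\bigr].
\]
Since $\alpha$ and $\Theta''$ are bounded and continuous, dominated
convergence applies along a subsequence as $w\to y$ in $L^2H^1$.
This proves \eqref{eq:master}.
\end{proof}

\subsection{The sign of the pressure work}

\begin{lemma}\label{lem:sign}
There are $\omega_K\ge0$, with $\omega_K\to0$ in $L^1(Q)$, such that
\[
 \Cov(p^K_\bullet,\Div u_\bullet)\ge-\omega_K\quad\text{almost everywhere}.
\]
\end{lemma}
\begin{proof}
On $\{\rho=0\}$ the covariance vanishes by \eqref{eq:dichotomy}.
On $\{\rho>0\}$ we have $V=0$, so that $\alpha(V)=1$ and
$\Theta''(V)=I$. Since $\E G=0$, the expectation in \eqref{eq:master}
equals $\E[\mu|G|^2+H_\bullet:G]$ there. On $\{\rho=0\}$ it is bounded
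below by $-\E[|\St(\nabla y)+H_\bullet||G|]$, an integrable function
independent of $R$ and $N$.

Let $R\downarrow0$ and then $N\to\infty$. The result is an inequality
between integrable functions, tested against an arbitrary $\varphi\ge0$.
It therefore holds pointwise. In particular, $\E[H_\bullet:G]\le0$ on
$\{\rho>0\}$, which means that
\[
 \Cov(p^K_\bullet,\Div y_\bullet)\ge\Cov(\Sigma_\bullet,\nabla y_\bullet).
\]
By \eqref{eq:young-decomp},
$\Cov(p^K_\bullet,\Div z^K_\bullet)=\Cov(p^K_\bullet,p_\bullet-p^K_\bullet)$.
This is nonnegative, since both entries are nondecreasing functions of
$\rho_\bullet$. Together with Lemma~\ref{lem:monotone}, these facts prove
the assertion with
\[
 \omega_K=\nu^{-1}|\Cov(\Sigma_\bullet,\nabla z^K_\bullet)| .
\]
Finally, $|\Sigma_n|\le\epsilon\,\eta_{\delta_n}*|\zeta_n|+C_\epsilon$.
Hence \eqref{eq:z-L2} and \eqref{eq:small} give
$\norm{\omega_K}_1\le C\epsilon+C_\epsilon2^{-\theta K}$ for every
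$\epsilon>0$.
\end{proof}

\subsection{Logarithmic renormalization of the energy defect}
Define
\[
 P_K(r)=r\int_0^r\frac{p^K(r')}{r'^2}\dd r',\qquad
 \mathfrak D_K=\E P_K(\rho_\bullet)-P_K(\rho),\qquad
 \mathfrak D=\E P(\rho_\bullet)-P(\rho).
\]
The function $P_K$ is convex, has a bounded derivative, and satisfies
$rP_K'-P_K=p^K$. Since $P_{K+1}-P_K$ is also convex, we have
$0\le\mathfrak D_K\uparrow\mathfrak D\in L^1(Q)$.

Apply Lemma~\ref{lem:renorm} to $P_K(\rho_n)$ and to $P_K(\rho)$.
Pass to the limit in the first equation, using \eqref{eq:kinetic} for the
flux, and subtract the second. This gives
\begin{equation}\label{eq:defect}
 \partial_t\mathfrak D_K+\Div(\mathfrak D_Ku)=F_K
 :=-\Cov(p^K_\bullet,\Div u_\bullet)-e_K\Div u,
\end{equation}
where $e_K=\E p^K_\bullet-p^K(\rho)$. Here
$\mathfrak D_K\in L^\infty L^\gamma$ and $F_K\in L^2(Q)$.
Strong convergence of the initial densities gives $\mathfrak D_K(0)=0$.

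We need a bound on $e_K$ that is uniform in $K$. Put
$\bar p=\E p_\bullet$ and $\sigma^2=\Var(p_\bullet)$. If $\bar p>0$, let
$r_*=p^{-1}(\bar p)$. Concavity of $p^{-1}$ gives
$\rho_\bullet\ge r_*\min\{p_\bullet/\bar p,1\}$, and hence
$\rho\ge r_*(1-\sigma/\bar p)_+$. Since $p(\vartheta r)\ge\vartheta^\gamma p(r)$
for $0\le\vartheta\le1$, it follows that
$0\le\bar p-p(\rho)\le\gamma\sigma$. Consequently,
\begin{equation}\label{eq:domination}
 |e_K|\le\E|p_\bullet-p(\rho)|\le(1+\gamma)\sigma,\qquad
 e_K\to\bar p-p(\rho)\le(\gamma-1)\mathfrak D .
\end{equation}
The last inequality follows termwise from \eqref{eq:pressure}.
By \eqref{eq:variance}, $\sigma\in L^2(Q)$.

We now follow the closing argument of \cite{LLS}. An additional
truncation of the weight is needed, since $\omega_K$ is small only in
$L^1$. Let $T_M$ be smooth, bounded, nondecreasing, and concave, with
$T_M(r)=r$ for $r\le M$. For $\varepsilon>0$, apply
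Lemma~\ref{lem:renorm} to the pair $(\rho,\mathfrak D_K)$ and the
function $T_M(\rho)\log(1+\mathfrak D_K/\varepsilon)$. We obtain
\[
\begin{aligned}
 \int_{\TT}T_M(\rho)\log\Bigl(1+\frac{\mathfrak D_K}\varepsilon\Bigr)(t)
 ={}&\int_0^t\!\!\int_{\TT}\frac{T_M(\rho)}{\varepsilon+\mathfrak D_K}
      (F_K-\mathfrak D_K\Div u)\\
 &+\int_0^t\!\!\int_{\TT}(T_M(\rho)-\rho T_M'(\rho))
      \log\Bigl(1+\frac{\mathfrak D_K}\varepsilon\Bigr)\Div u .
\end{aligned}
\]
By Lemma~\ref{lem:sign}, $F_K\le\omega_K+|e_K||\Div u|$.
Let $K\to\infty$, with $M$ and $\varepsilon$ fixed. By
\eqref{eq:domination} and dominated convergence, the upper limit of the
first integral on the right is at most $\gamma\int_Q\rho|\Div u|$.
The second integral is at most
\[
 \int_{\{\rho>M\}}\rho\log(1+\mathfrak D/\varepsilon)|\Div u| .
\]
This tends to zero as $M\to\infty$, because the logarithm belongs to
every finite $L^q(Q)$. Therefore
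\begin{equation}\label{eq:log}
 \int_Q\rho\log(1+\mathfrak D/\varepsilon)\le\gamma T\int_Q\rho|\Div u|<\infty
 \qquad\text{for every }\varepsilon>0 .
\end{equation}
Letting $\varepsilon\downarrow0$ shows that $\mathfrak D=0$ on
$\{\rho>0\}$. On $\{\rho=0\}$ the same holds by \eqref{eq:dichotomy}.
Since $P$ is strictly convex, $\rho_\bullet=\rho$ almost everywhere.
Thus $\rho_n\to\rho$ in measure.

\subsection{The velocity gradient and the vacuum set}
So far we have no strong convergence of $u_n$ on $\{\rho=0\}$.
We obtain it from \eqref{eq:master} with a large truncation radius.

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
Convergence of the density has been proved. By \eqref{eq:decomp}, it
implies that $\Div z_n^K$ converges in $L^1(Q)$, and hence in
$L^{3/2}(Q)$ by \eqref{eq:z-L2}. The same is then true of $\nabla z_n^K$.
Therefore $G=\nabla u_\bullet-\nabla u$ does not depend on $K$.

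The pressure no longer contributes to \eqref{eq:master}. Indeed,
$p^K_\bullet=p^K(\rho)$ vanishes on $\{\rho=0\}$, while
$\E[\Theta''(V)G]=\E G=0$ on $\{\rho>0\}$.
Take $\varphi=\varphi(t)$ and let $K\to\infty$. By \eqref{eq:z-L2} and
\eqref{eq:small}, $\nabla y\weakto\nabla u$ in $L^2(Q)$. Hence
\[
 \int_Q\varphi\,\E\bigl[\mu\alpha(V)|G|^2
 +(\St(\nabla u)+\Sigma_\bullet):\Theta''(V)G\bigr]
 \le\frac CN\norm\varphi_\infty .
\]
As $R\to\infty$ with $N$ fixed, $\alpha\to1$ and $\Theta''\to I$
boundedly. Letting $N\to\infty$ afterwards, we arrive at
\[
 \int_Q\varphi\bigl[\mu\Var(\nabla u_\bullet)
 +\Cov(\Sigma_\bullet,\nabla u_\bullet)\bigr]\le0 .
\]
By Lemma~\ref{lem:monotone}, the variance vanishes. Thus
$\nabla u_n\to\nabla u$ in measure, and so in $L^1(Q)$.
It follows from \eqref{eq:zeta} that $\zeta_n\to Du$ in $L^1(Q)$.
Lemma~\ref{lem:monotone} now gives $\tau_\bullet\in\partial\Psi(Du)$.
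This set is closed and convex, so it contains $\Sigma=\E\tau_\bullet$.
\end{proof}

\section{Passage to the limit and proof of the main theorem}\label{sec:limit}

Choose $\delta_n\downarrow0$ and set
$\rho_{0n}=\eta_{\delta_n}*\rho_0+\delta_n$. Choose smooth $u_{0n}$ such
that $\sqrt{\rho_{0n}}\,u_{0n}\to m_0/\sqrt{\rho_0}$ in $L^2(\TT)$, where
the quotient is zero on $\{\rho_0=0\}$. Then $\rho_{0n}\to\rho_0$ in
$L^\gamma$, $\rho_{0n}u_{0n}\to m_0$ in $L^1$, and the initial energies
converge. Proposition~\ref{prop:fixed} provides $\delta_n$-solutions on
$[0,1/\delta_n]$ with these data.

Apply Proposition~\ref{prop:compact} for $T=1,2,\dots$, and take a
diagonal subsequence. The limit $(\rho,u,\Sigma)$ is defined for all
times and satisfies condition (3) of Definition~\ref{def:weak}.

Fix $T$. Proposition~\ref{prop:pressure} and convergence in measure give
$p(\rho)\in L^s(Q)$, and
\[
 p(\rho_n)\to p(\rho),\qquad P(\rho_n)\to P(\rho)\qquad\text{in }L^1(Q).
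\]
By \eqref{eq:kinetic}, $\sqrt{\rho_n}\,u_n\to\sqrt\rho\,u$ in $L^2(Q)$.
Hence $\rho_nu_n\to\rho u$ and $\rho_nu_n\otimes u_n\to\rho u\otimes u$
in $L^1(Q)$. The viscous stresses converge weakly, and $g_n\to0$ in
$L^{5/4}(Q)$. We can therefore pass to the limit in the weak forms of
both equations, including their initial terms.
Lemma~\ref{lem:renorm} shows that the continuity equation is renormalized.

The energies converge in $L^1(0,T)$, and thus for almost every $t$ along
a further subsequence. The Newtonian dissipation is weakly lower
semicontinuous. The products $\tau_n:\zeta_n$ are equi-integrable and
converge weakly to $\E\tau_\bullet:Du=\Sigma:Du$. Thus
\eqref{eq:delta-energy} yields \eqref{eq:energy}.
This proves Theorem~\ref{thm:main}.\qed

\section{Scope and remaining questions}\label{sec:scope}

The theorem does not reach the range of adiabatic exponents known for
Newtonian fluids. The restriction comes from two estimates. If the
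filtering lengths are $\ell_j=2^{-aj}$, then \eqref{eq:level-inertia} and
\eqref{eq:level-gradient} are summable precisely when
\[
 \frac23+\frac1\gamma<a<\frac56-\frac1{2\gamma}.
\]
This interval is nonempty exactly for $\gamma>9$. We do not claim that
the threshold is optimal.

The Newtonian part of the stress is essential to the argument. Its
linearity allows $z^K$ to cancel the large values of the pressure, and
the subquadratic growth of $\Psi$ makes the remaining products
equi-integrable. Pure power laws, and Herschel--Bulkley fluids with zero
viscosity at infinite strain rate, are therefore not covered.

Periodicity is used in the last step of Section~\ref{sec:compact}, where
the test function is constant in space. A no-slip boundary would require
a pressure decomposition up to the boundary. Finally, we prove neither
uniqueness nor equality in \eqref{eq:energy}.

\end{document}
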